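# Every generalized perimeter has a unique curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chambolle, Morini and Ponsiglione introduced generalized perimeters and asked which continuity assumption on the curvature, if any, is needed for the associated flow to be unique. We show that for flows of perimeters none is needed: the curvature need not even exist. For every generalized perimeter, the level-set Almgren–Taylor–Wang scheme converges, with an explicit error bound that holds through singularities. The limit is the unique solution of an intrinsic formulation with a comparison principle, and it is stable under Γ-convergence of the perimeter. We allow any norm as mobility, nonlinear velocity laws and Lipschitz forcing. The main idea is that the distance between two discrete flows with different time steps obeys the Crandall–Liggett recursion.

## 1. Introduction

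### 1.1 Setting

Following [CMP1], a *generalized perimeter* is a map $J$ from the measurable subsets of $\mathbb R^N$, modulo null sets, to $[0,\infty]$ such that:

- $J(\emptyset)=J(\mathbb R^N)=0$, and $J$ is finite on Euclidean balls and their complements;
- $J$ is translation invariant and lower semicontinuous in $L^1_{loc}$;
- $J(E\cup F)+J(E\cap F)\le J(E)+J(F)$.

Fix a norm $\|\cdot\|$, with dual norm $\psi$. Distances and open balls $B(x,r)$ refer to $\|\cdot\|$. We study the formal law
$$V=-\psi(\nu)\,G(x,t,\kappa),\tag{1}$$
where $V$ is the velocity along the outer normal $\nu$ and $\kappa$ is the first variation of $J$. We assume that each $G(x,t,\cdot)$ is an increasing homeomorphism of $\mathbb R$, and that
$$|G(x,t,\kappa)-G(y,s,\kappa)|\le L(\|x-y\|+|t-s|),\qquad M(\Lambda):=\sup_{x,\,t,\,|\kappa|\le\Lambda}|G(x,t,\kappa)|<\infty$$
for some $L\ge0$ and all $\Lambda\geq 0$. The case treated in [CMP1] is the Euclidean norm with $G=\kappa$, so $L=0$.

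Let $\mathcal C$ be the class of sets that are bounded or have bounded complement. Call $\emptyset$ and $\mathbb R^N$ *trivial*. Write $\operatorname{spt}E$ for the support of the measure $\chi_E\,dx$. For nontrivial $E$, the signed distance
$$d_E=\operatorname{dist}(\cdot,\operatorname{spt}E)-\operatorname{dist}(\cdot,\operatorname{spt}E^c)$$
is 1-Lipschitz.

Given a nontrivial $E\in\mathcal C$, $h>0$ and $t\ge0$, define the continuous *potential* $f$ by
$$G(x,t,f(x))=-d_E(x)/h.\tag{2}$$
An *$(h,t)$-step from $E$* is any minimizer of
$$F\mapsto J(F)+\int(\chi_E-\chi_F)f\,dx.\tag{3}$$
A step leaves a trivial set unchanged. For $G=\kappa$, (3) is the functional $J(F)+\frac1h\int_{E\triangle F}|d_E|$ of [ATW, LS].

A *discrete flow* with time step $h$ is a sequence in which $E_m$ is an $(h,mh)$-step from $E_{m-1}$.

Throughout, $u_0$ is continuous and constant outside a compact set, and
$$\mu(r)=\sup_{\|x-y\|\le r}|u_0(x)-u_0(y)|.$$
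Choose a discrete flow $(E^\lambda_m)$ from each set $\{u_0>\lambda\}$. As in [Ch, CMP1], put
$$u_h(x,t)=\sup\{\lambda:\ x\in\operatorname{spt}E^\lambda_{\lfloor t/h\rfloor}\}.$$

### 1.2 Previous results

In [CMP1], subsequences of $u_h$ converge to viscosity solutions if $\kappa$ exists on smooth sets, is continuous, and satisfies a lower bound on balls. Uniqueness requires in addition uniform continuity of $\kappa$ or a first-order condition. The authors note that crystalline perimeters are excluded, and write: "It is not clear at the present which is (if any) the weakest continuity assumption on $\kappa$ yielding the uniqueness of the geometric flow."

Nonsmooth perimeters have since been treated one class at a time.

- **Local anisotropic perimeters** $P_\phi(E)=\int_{\partial^*E}\phi(\nu)$. Chambolle, Morini, Novaga and Ponsiglione [CMP2, CMNP] treat arbitrary norms $\phi$, for laws linear in $\kappa$. Giga and Požár [GP1, GP2] treat nonlinear laws, for piecewise linear $\phi$.
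- **Minkowski contents.** Cagnetti, Morini and Reggiani [CMR] treat the isotropic case. Anastasi, Cagnetti and Morini [ACM] treat the anisotropic case, under a compatibility condition on the mobility, and prove convergence to the local flow.
- **Nonlinear laws.** De Gennaro [DG] extends [CMP1] under the same assumptions on $\kappa$. He lists crystalline perimeters, and uniqueness with space-dependent forcing, as open.
- **General $J$.** De Luca, Diana and Ponsiglione [DDP] obtain subsequential limits of the scheme for periodic Lipschitz subgraphs.

The general stability theorem of [CDNP] assumes convergence of the curvatures. I know of no earlier error bound for the scheme that holds through singularities, even for the Euclidean perimeter.

### 1.3 New results

Call $(\rho,\Lambda)$ *admissible* if there are $A,A'\subset B(0,\rho)$ with $J(A)<\Lambda|A|$ and $J(\mathbb R^N\setminus A')<\Lambda|A'|$. Every $\rho>0$ belongs to an admissible pair. Set
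$$\omega(\tau)=\inf\{2\rho+M(\Lambda)\tau:\ (\rho,\Lambda)\text{ admissible}\}.$$
This function is continuous, nondecreasing and concave, with $\omega(0)=0$. Hence, for $\sigma>0$,
$$\omega(\tau)\le\omega(\sigma)\max\{1,\tau/\sigma\}\le\omega(\sigma)(1+\tau^2/\sigma^2).\tag{4}$$

**Theorem A (convergence).** *For every generalized perimeter, $u_h$ is independent of the choice of minimizers. As $h\to0$ it converges to a continuous function $u$, uniformly on $\mathbb R^N\times[0,T]$ for every $T$. For $t\ge h$,*
$$\|u_h(\cdot,t)-u(\cdot,t)\|_\infty\le\mu\Big(e^{Lt}\big[11\,\omega(\sqrt{th})+2Lt\sqrt{th}\,\big]\Big).\tag{5}$$
*In particular, if $G=\kappa$, $u_0$ is Lipschitz and $th\le1$, the error is at most*

- *$C(th)^{1/(2N+2)}$ for every $J$;*
- *$C(th)^{1/4}$ for every $P_\phi$, smooth or crystalline;*
- *$C(th)^{1/(2+2s)}$ for the fractional perimeter with kernel $|z|^{-N-s}$.*

*For all but countably many $\lambda$, all discrete flows from $\{u_0>\lambda\}$ converge in $L^1_{loc}(\mathbb R^N\times[0,\infty))$ to $\{u>\lambda\}$.*

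To characterize $u$ without the scheme, we use one-sided variational curvature bounds. Let $J(E)<\infty$ and let $f$ be continuous. We write
$$\begin{aligned}\kappa_E\le f\quad&\text{if}\quad J(E)\le J(E\setminus W)+\textstyle\int_Wf\quad\text{for all bounded }W\subset E,\\ \kappa_E\ge f\quad&\text{if}\quad J(E\cup W)\ge J(E)+\textstyle\int_Wf\quad\text{for all bounded }W\subset E^c.\end{aligned}$$

The *dual data* are $J^*(E)=J(E^c)$ and $G^*(x,t,\kappa)=-G(x,t,-\kappa)$. They have the same $L$, $M$ and $\omega$. Complements of discrete flows are discrete flows for the dual data.

**Definition.** Consider a closed subset of $\mathbb R^N\times[0,T]$ whose slices $E(t)$ all lie in a fixed ball, or all contain the complement of a fixed ball. It is a *subflow* if the following hold.

- **(S1)** Each of its points $(x,t)$ with $t>0$ is a limit of its points at times less than $t$.
- **(S2)** Let $F\in\mathcal C$ with $\kappa_F\ge g$, and put $a(t)=\operatorname{dist}(E(t),\operatorname{spt}F^c)$. Suppose that $t_0\in(0,T]$, $v\in\mathbb R$, $0<a(t_0)<\infty$, and $a(t)\ge a(t_0)+v(t_0-t)$ for all $t<t_0$ near $t_0$. Then there are $x\in E(t_0)$ and $y\in\operatorname{spt}F^c$ with
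$$\|x-y\|=a(t_0),\qquad v+G(x,t_0,g(y))\le0.$$

A *subsolution* is an upper semicontinuous $w:\mathbb R^N\times[0,T]\to\mathbb R$, constant outside a compact set, such that every $\{w\ge\lambda\}$ is a subflow. A function $w$ is a *supersolution* if $-w$ is a subsolution for the dual data. A *solution* is both.

Condition (S2) is the viscosity inequality for (1), tested on all sets with a variational curvature bound. It is in the spirit of Ilmanen's avoidance principle [I] and of the faceted test functions of [GP1]. Regular evolutions satisfy it (Proposition 11).

**Theorem B (well-posedness).** *For every generalized perimeter, $u$ is the unique solution with initial datum $u_0$. If $w$ is a subsolution, $w'$ is a supersolution and $w(\cdot,0)\le w'(\cdot,0)$, then $w\le w'$.*

For sets in $\mathcal C$, write $E_n\to E$ if the sets $E_n\triangle E$ lie in a fixed ball and $|E_n\triangle E|\to0$.

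**Theorem C (stability).** *Let $J_n$ and $J$ be generalized perimeters, and suppose that $J_n$ Γ-converges to $J$ on $\mathcal C$ for this convergence. Keep $G$, $\psi$ and $u_0$ fixed. Then the solutions $u^n$ converge to $u$ uniformly on $\mathbb R^N\times[0,T]$. So do the discrete solutions $u^n_{h_n}$, for every sequence $h_n\to0$.*

Whenever an earlier theory identifies the limits of the same scheme, $u$ is a solution in that theory. Cases that are new include:

- power laws $G=|\kappa|^{\alpha-1}\kappa$, $\alpha>0$, for $P_\phi$ with an arbitrary norm $\phi$;
- Minkowski flows with an arbitrary norm as mobility;
- $J(E)=\int|E\triangle(E+z)|\,d\pi(z)$ for any measure $\pi\geq0$ with $\int\min\{1,|z|\}\,d\pi<\infty$, however singular;
- arbitrary finite sums, such as a crystalline plus a fractional perimeter.

As in [CMP1], boundaries are compact. We do not treat nonvariational curvatures or nonconvex mobilities. Uniqueness refers to the definition above, not to a formulation using only smooth test sets.

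The method adapts ideas from nonlinear semigroup theory: the recursion of Crandall and Liggett [CL], Kobayashi's form of their estimate [K], and Bénilan's uniqueness argument [B]. We use the distance between two sets in place of a Banach norm.

## 2. Basic estimates

Define
$$\operatorname{gap}(E,F)=\operatorname{dist}(\operatorname{spt}E,\operatorname{spt}F^c)\in[0,\infty].$$
If $E,F\in\mathcal C$ have positive gap, then $E\subset F$, so $E$ or $F^c$ is bounded. If moreover one of them is trivial, then $E=\emptyset$ or $F=\mathbb R^N$.

The first lemma is the classical cut-and-paste comparison, applied to translates.

**Lemma 1.** *Let $\kappa_E\le f$ and $\kappa_F\ge g$, with $E$ or $F^c$ bounded. Suppose that $f(x)<g(y)$ whenever $x\in\operatorname{spt}E$, $y\in\operatorname{spt}F^c$ and $\|x-y\|<r$. Then $\operatorname{gap}(E,F)\ge r$.*

*Proof.* Let $\|z\|<r$. The set $W=(E+z)\setminus F$ is bounded, and
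$$J(E+z)\le J((E+z)\cap F)+\int_Wf(y-z)\,dy,\qquad J(F)+\int_Wg\le J((E+z)\cup F).$$
Adding and using submodularity gives $\int_W(g(y)-f(y-z))\,dy\le0$. The integrand is positive a.e. on $W$, so $|W|=0$.

Suppose that $x\in\operatorname{spt}E$, $y\in\operatorname{spt}F^c$ and $\|x-y\|<r$. Put $A=E\cap B(x,\varepsilon)$ and $A'=F^c\cap B(y,\varepsilon)$. For small $\varepsilon$, the previous paragraph gives $|(A+z)\cap A'|=0$ for every $z$. But the integral of this quantity over $z$ is $|A||A'|>0$, a contradiction. ∎

**Lemma 2.** *Steps exist. A step $E'$ with potential $f$ satisfies both $\kappa_{E'}\le f$ and $\kappa_{E'}\ge f$.*

*Proof.* The integrand in (3) is nonnegative outside the bounded set $\{|d_E|\le hM(0)\}$. So the functional is bounded below and lower semicontinuous. It is submodular, and finite at $\emptyset$ or at $\mathbb R^N$.

Subtract its infimum and call the result $\mathcal G$. Then $\mathcal G(A\cup A')\le\mathcal G(A)+\mathcal G(A')$. If $\mathcal G(A_i)\le2^{-i}$, lower semicontinuity gives $\mathcal G(\bigcup_{i\ge n}A_i)\le2^{1-n}$. Hence $\bigcap_n\bigcup_{i\ge n}A_i$ is a minimizer.

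The curvature bounds follow by comparing $E'$ with $E'\setminus W$ and $E'\cup W$. ∎

Balls need not have bounded curvature, so we use Cheeger-type sets as barriers. Let $(\rho,\Lambda)$ be admissible. The argument just given produces a minimizer $K$ of $J(K)-\Lambda|K|$ among subsets of $B(0,\rho)$, and the minimum is negative. Doing the same for $J^*$, we obtain sets of positive measure
$$K,K^*\subset B(0,\rho),\qquad\kappa_K\le\Lambda,\qquad\kappa_{(K^*)^c}\ge-\Lambda.\tag{6}$$

**Lemma 3.** *A step changes a set of $\mathcal C$ only within a bounded region, so it can be iterated. For a discrete flow, $i\le j$ and $x\in\mathbb R^N$,*
$$\operatorname{dist}(x,\operatorname{spt}E_j^c)\ge\operatorname{dist}(x,\operatorname{spt}E_i^c)-\omega((j-i)h).$$
*The same holds with $E_i,E_j$ in place of their complements.*

*Proof.* Let $E'$ be a step from a nontrivial $E\in\mathcal C$, with potential $f$. Take $K$ as in (6), and put $r=\operatorname{gap}(K+x,E)-hM(\Lambda)$.

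If $y$ is at distance less than $r$ from $\operatorname{spt}(K+x)$, then $-d_E(y)>hM(\Lambda)$. By (2), $f(y)>\Lambda$. Lemma 1 gives
$$\operatorname{gap}(K+x,E')\ge\operatorname{gap}(K+x,E)-hM(\Lambda).\tag{7}$$
This also holds for trivial $E$.

For any $F$, the numbers $\operatorname{gap}(K+x,F)$ and $\operatorname{dist}(x,\operatorname{spt}F^c)$ differ by at most $\rho$. So (7) and its dual show that $E'\triangle E$ lies in the bounded set $\{|d_E|\le2\rho+hM(\Lambda)\}$.

Iterating (7) and minimizing over $(\rho,\Lambda)$ gives the stated inequality. The other one is its dual. ∎

**Lemma 4.** *Let $E,F\in\mathcal C$ with $\operatorname{gap}(E,F)\ge\delta>0$. If they are nontrivial, then $d_E\ge d_F+\delta$. Any $(h,t)$-steps $E',F'$ from them satisfy $\operatorname{gap}(E',F')\ge\delta/(1+Lh)$.*

*Proof.* We may assume that both sets are nontrivial.

If $x\in\operatorname{spt}E$, the closed ball of radius $-d_E(x)$ about $x$ lies in $\operatorname{spt}E$, so $-d_F(x)\ge-d_E(x)+\delta$. The case $x\in\operatorname{spt}F^c$ is symmetric. At any other point,
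$$d_E(x)-d_F(x)=\operatorname{dist}(x,\operatorname{spt}E)+\operatorname{dist}(x,\operatorname{spt}F^c)\ge\delta.$$

Let $f,g$ be the two potentials. If $(1+Lh)\|x-y\|<\delta$, then
$$G(y,t,f(x))\le-\frac{d_E(x)}h+L\|x-y\|\le\frac{-d_F(y)-\delta+(1+Lh)\|x-y\|}h<G(y,t,g(y)).$$
Thus $f(x)<g(y)$, and Lemma 1 applies. ∎

## 3. Comparing two time steps

**Lemma 5.** *Let $E$ be an $(h,t)$-step from $E^-$, and let $F$ be a $(k,s)$-step from $F^-$. Suppose that*
$$\operatorname{gap}(E^-,F)\ge\alpha>0,\qquad\operatorname{gap}(E,F^-)\ge\beta>0,\qquad\frac{\alpha-r}h+\frac{\beta-r}k\ge L(r+|t-s|).$$
*Then $\operatorname{gap}(E,F)\ge r$.*

For $L=0$ this says that $\operatorname{gap}(E,F)\ge(k\alpha+h\beta)/(h+k)$. This is the Crandall–Liggett recursion, with the inequality reversed.

*Proof.* If $E^-$ or $F^-$ is trivial, then $E=\emptyset$ or $F=\mathbb R^N$, and the gap is infinite. Otherwise let $f,g$ be the two potentials. Since $E^-\subset F$, Lemma 3 shows that $E$ or $F^c$ is bounded.

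Let $x\in\operatorname{spt}E$ and $y\in\operatorname{spt}F^c$ with $\|x-y\|<r$. The hypotheses give $d_{E^-}(y)\ge\alpha$ and $d_{F^-}(x)\le-\beta$. Signed distances are 1-Lipschitz, so
$$d_{E^-}(x)>\alpha-r,\qquad-d_{F^-}(y)>\beta-r.$$
By (2),
$$G(y,s,f(x))<-\frac{\alpha-r}h+L(r+|t-s|)\le\frac{\beta-r}k<G(y,s,g(y)).$$
Hence $f(x)<g(y)$, and Lemma 1 applies. ∎

The recursion needs positive gaps, and these cannot be expected when the two flows are observed at very different times. We therefore use it only near the diagonal, and use Lemma 3 elsewhere.

**Proposition 6.** *Let $(E_i)$ and $(F_j)$ be discrete flows with time steps $h$ and $k$. Let $m,n\ge1$, $t\ge\max\{mh,nk\}$, and*
$$\sigma=\sqrt{(mh-nk)^2+mh^2+nk^2}.$$
*If $\operatorname{gap}(E_0,F_0)\ge\delta$ and $\delta e^{-Lt}>11\omega(\sigma)+2L\sigma t$, then*
$$\operatorname{gap}(E_m,F_n)\ge\delta e^{-Lt}-2\omega(\sigma)-2L\sigma t>0.$$

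*Proof.* For $0\le i\le m$ and $0\le j\le n$, put
$$a_{ij}=\operatorname{gap}(E_i,F_j),\qquad Q_{ij}=(ih-jk)^2+ih^2+jk^2,$$
$$b_{ij}=\delta(1+Lh)^{-i}-2L\sigma ih-\omega(\sigma)(1+Q_{ij}/\sigma^2).$$
Since $Q_{mn}=\sigma^2$, it suffices to prove $a_{ij}\ge b_{ij}$. We use induction on $i+j$. By Lemma 3,
$$a_{ij}\ge a_{i-l,j}-\omega(lh)\quad(0\le l\le i),\qquad a_{ij}\ge a_{i,j-l}-\omega(lk)\quad(0\le l\le j).\tag{8}$$

*Case 1: $i=0$ or $j=0$.* By (8) and (4), $a_{ij}\ge\delta-\omega(|ih-jk|)\ge b_{ij}$.

*Case 2: $|ih-jk|\ge2\sigma$.* Suppose that $ih-jk\ge2\sigma$. Since $h\le\sigma$, there is $l\le i$ with $\tau=lh\in[\sigma,2\sigma]$. Then
$$Q_{ij}-Q_{i-l,j}\ge\tau\big(2(ih-jk)-\tau\big)\ge\sigma\tau.$$
By (4), $b_{i-l,j}-b_{ij}\ge\omega(\sigma)\tau/\sigma\ge\omega(\tau)$. Now use (8) and the induction hypothesis. If $jk-ih\ge2\sigma$, do the same in the index $j$.

*Case 3: $i,j\ge1$ and $|ih-jk|<2\sigma$.* Both $Q_{i-1,j}$ and $Q_{i,j-1}$ are at most $(3\sigma)^2+\sigma^2$. So $b_{i-1,j}$ and $b_{i,j-1}$ are positive, by the assumption on $\delta$. Moreover,
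$$\frac{Q_{i-1,j}-Q_{ij}}h=-2(ih-jk)=-\frac{Q_{i,j-1}-Q_{ij}}k.$$
Therefore
$$\frac{b_{i-1,j}-b_{ij}}h+\frac{b_{i,j-1}-b_{ij}}k=L\delta(1+Lh)^{-i}+2L\sigma\ge L(b_{ij}+|ih-jk|).$$
Apply Lemma 5 with $\alpha=b_{i-1,j}$, $\beta=b_{i,j-1}$ and $r=b_{ij}$. ∎

## 4. Proof of Theorem A

**Lemma 7.** *The function $u_h(\cdot,t)$ has modulus of continuity $r\mapsto\mu(e^{Lt}r)$. Every discrete flow with $\{u_0>\lambda\}\subset E_0\subset\{u_0\ge\lambda\}$ satisfies, up to null sets,*
$$\{u_h(\cdot,mh)>\lambda\}\subset E_m\subset\{u_h(\cdot,mh)\ge\lambda\}.\tag{9}$$
*For $i\le j$ and $r=\omega((j-i)h)$,*
$$\min_{\|y-x\|\le r}u_h(y,ih)\le u_h(x,jh)\le\max_{\|y-x\|\le r}u_h(y,ih).\tag{10}$$

*Proof.* Trivial sets do not move, so $\min u_0\le u_h\le\max u_0$.

If $\lambda-\lambda'>\mu(e^{Lmh}r)$ with $r>0$, then $\operatorname{gap}(E_0^\lambda,E_0^{\lambda'})\ge e^{Lmh}r$. By Lemma 4, $\operatorname{gap}(E_m^\lambda,E_m^{\lambda'})\ge r$. Thus $x\in\operatorname{spt}E_m^\lambda$ implies $B(x,r)\subset E_m^{\lambda'}$. This proves the modulus of continuity, and also (9) for $E_m^\lambda$.

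For any other flow as in the statement, Lemma 4 gives $E_m^{\lambda+\varepsilon}\subset E_m\subset E_m^{\lambda-\varepsilon}$ for every $\varepsilon>0$. So (9) holds in general.

If $\lambda$ exceeds the maximum in (10), then $\operatorname{dist}(x,\operatorname{spt}E_i^\lambda)>r$. By Lemma 3, $x\notin\operatorname{spt}E_j^\lambda$. This proves the upper bound. The lower bound follows in the same way from the complements. ∎

By (9), $u_h$ does not depend on the chosen minimizers, and $-u_h$ is the discrete solution for the dual data and the initial datum $-u_0$. By (10), for $t\le T$ it is constant outside a compact set independent of $h$.

Take $m,n,t,\sigma$ as in Proposition 6. Let $\delta>e^{Lt}[11\omega(\sigma)+2L\sigma t]$ and $\lambda-\lambda'>\mu(\delta)$. Apply the proposition to the $h$-flow from $\{u_0>\lambda\}$ and the $k$-flow from $\{u_0>\lambda'\}$. With (9), this gives
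$$\{u_h(\cdot,mh)>\lambda\}\subset\{u_k(\cdot,nk)\ge\lambda'\}.$$
Exchanging the roles of $h$ and $k$, we obtain
$$\|u_h(\cdot,mh)-u_k(\cdot,nk)\|_\infty\le\mu\big(e^{Lt}[11\omega(\sigma)+2L\sigma t]\big).\tag{11}$$

For $t\ge\max\{h,k\}$, use (11) with $m=\lfloor t/h\rfloor$ and $n=\lfloor t/k\rfloor$. For smaller $t$, both functions are within $\mu(\omega(t))$ of $u_0$, by (10). So $(u_h)$ is uniformly Cauchy on $\mathbb R^N\times[0,T]$.

Its limit $u$ has the spatial modulus of Lemma 7. For $s\le t$, (10) gives
$$\min_{\|y-x\|\le\omega(t-s)}u(y,s)\le u(x,t)\le\max_{\|y-x\|\le\omega(t-s)}u(y,s).\tag{12}$$
Hence $u$ is continuous. As $k\to0$ we have $\sigma^2\to(t-mh)^2+mh^2\le th$, and (11) gives (5).

For the explicit rates, note that $M(\Lambda)=\Lambda$ when $G=\kappa$. If $(\rho,C\rho^{-s})$ is admissible for $\rho\le1$, then $\omega(\tau)\le C'\tau^{1/(1+s)}$ for $\tau\le1$. Testing with Euclidean balls gives this for the $s$-fractional perimeter, and with $s=1$ for $P_\phi$.

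For arbitrary $J$, let $A$ be the intersection of the $2N$ Euclidean unit balls centred at $\pm(1-\rho)e_i$. It contains the Euclidean ball of radius $\rho$ about $0$ and lies in $[-\rho,\rho]^N$. By submodularity, $J(A)$ and $J(A^c)$ are bounded independently of $\rho$. So the exponent $s=N$ always works.

Finally, $\{u=\lambda\}$ is null in space-time for all but countably many $\lambda$. For such $\lambda$, the convergence of the sets follows from (9). ∎

## 5. Proof of Theorem B

### 5.1 Existence

**Proposition 8.** *The limit $u$ is a solution.*

*Proof.* By duality it suffices to show that $E(t)=\{u(\cdot,t)\ge\lambda\}$ is a subflow. Property (S1) follows from (12).

Let $F,g,a,t_0,v$ be as in (S2), and suppose that its conclusion fails. Since $a(t_0)>0$, either $F^c$ is bounded or $\lambda$ exceeds the value of $u$ at infinity. In both cases the pairs $(x,y)$ below stay in a compact set when $\eta$ is small. Hence there is $\eta\in(0,t_0)$ such that
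$$v-\eta+G(x,t,g(y))>0\tag{13}$$
whenever
$$y\in\operatorname{spt}F^c,\qquad t\in[t_0-\eta,t_0],\qquad u(x,t)\ge\lambda-\eta,\qquad\|x-y\|\le a(t_0)+\eta.$$
Indeed, otherwise letting $\eta\to0$ would produce the pair required in (S2).

Fix $t_1<t_0$. Put $m_0=\lfloor t_0/h\rfloor$, $m_1=\lfloor t_1/h\rfloor$, and
$$r_m=a(t_0)+(v-\tfrac\eta2)(t_0-t_1)-(v-\eta)(m-m_1)h,\qquad m_1\le m\le m_0.$$
We take $t_1$ so close to $t_0$ that, for all small $h$,
$$0<r_m<a(t_0)+\eta,\qquad mh\ge t_0-\eta,\qquad r_{m_1}<a(t_1).$$
Note that $r_{m_1}$ does not depend on $h$.

Let $\varepsilon_h=h+\sup_{\mathbb R^N\times[0,T]}|u_h-u|$ and $E_m=E_m^{\lambda-\varepsilon_h}$. By (9),
$$E(t_0)\subset\operatorname{spt}E_{m_0},\qquad\operatorname{spt}E_m\subset\{u(\cdot,mh)\ge\lambda-2\varepsilon_h\}.$$
The second inclusion and compactness give $\liminf_{h\to0}\operatorname{gap}(E_{m_1},F)\ge a(t_1)$. So $\operatorname{gap}(E_{m_1},F)\ge r_{m_1}$ for small $h$. We also take $2\varepsilon_h\le\eta$.

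We claim that $\operatorname{gap}(E_m,F)\ge r_m$ for $m_1\le m\le m_0$. Assume this for $m-1$. We may suppose that $E_{m-1}$ is nontrivial; let $f$ be the potential of the step to $E_m$. If $x\in\operatorname{spt}E_m$, $y\in\operatorname{spt}F^c$ and $\|x-y\|<r_m$, then
$$d_{E_{m-1}}(x)>r_{m-1}-r_m=(v-\eta)h.$$
By (2) and (13),
$$G(x,mh,f(x))<-(v-\eta)<G(x,mh,g(y)).$$
So $f(x)<g(y)$, and Lemma 1 proves the claim.

It follows that $a(t_0)\ge r_{m_0}$. But $r_{m_0}\to a(t_0)+\eta(t_0-t_1)/2$ as $h\to0$, a contradiction. ∎

### 5.2 Comparison

Let $E(t)$ be a subflow and $F\in\mathcal C$, with the sets $E(t)$ or the set $F^c$ bounded. Put $a(t)=\operatorname{dist}(E(t),\operatorname{spt}F^c)$. By compactness $a$ is lower semicontinuous, and by (S1), $\liminf_{s\uparrow t}a(s)=a(t)$ for $t>0$.

This gives the following *first-crossing principle*. Let $b$ be $C^1$, with $a(t_1)>b(t_1)$ and $a\le b$ at some later time. Then there is $t_0>t_1$ such that $a>b$ on $[t_1,t_0)$ and $a(t_0)=b(t_0)$. If $b(t_0)>0$, then (S2) applies at $t_0$ with every $v<-b'(t_0)$.

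**Lemma 9.** *A subflow satisfies $\operatorname{dist}(x,E(t))\ge\operatorname{dist}(x,E(s))-\omega(t-s)$ for $s\le t$.*

*Proof.* Let $(\rho,\Lambda)$ be admissible, and let $r$ be a real number with
$$2\rho+M(\Lambda)(t-s)<r\le\operatorname{dist}(x,E(s)).$$
Take $F=(K^*+x)^c$ and $g=-\Lambda$, as in (6). For small $\varepsilon>0$, the function
$$b(\tau)=r-\rho-\varepsilon-(M(\Lambda)+2\varepsilon)(\tau-s)$$
is positive on $[s,t]$, and $a(s)>b(s)$. At a first crossing, (S2) would fail for $v=M(\Lambda)+\varepsilon$. So $a(t)>b(t)$.

Letting $\varepsilon\to0$ gives $\operatorname{dist}(x,E(t))\ge r-2\rho-M(\Lambda)(t-s)$. Now optimize over $r$ and $(\rho,\Lambda)$. ∎

**Proposition 10.** *If a subflow satisfies $E(0)\subset\{u_0\ge\lambda\}$, then $E(t)\subset\{u(\cdot,t)\ge\lambda\}$ for all $t\le T$.*

*Proof.* Fix $\lambda'<\lambda$ and $0<\delta<\operatorname{dist}(\{u_0\ge\lambda\},\{u_0\le\lambda'\})$. Let $(F_j)$ be a discrete flow from $\{u_0>\lambda'\}$ with time step $k\le T$, and put $\sigma=\sqrt{Tk}$. Take $k$ and $\varepsilon>0$ so small that
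$$\delta e^{-LT}>11\omega(\sigma)+(2L\sigma+\varepsilon)T.$$
For $jk\le T$ and $t\in[0,T]$, set
$$a_j(t)=\operatorname{dist}(E(t),\operatorname{spt}F_j^c),$$
$$b_j(t)=\delta e^{-Lt}-(2L\sigma+\varepsilon)t-\omega(\sigma)\Big(1+\frac{(t-jk)^2+jk^2}{\sigma^2}\Big).$$
Then $b_j(t)>0$ whenever $|t-jk|\le3\sigma$. Since $a_0(0)>\delta$, either all $E(t)$ or all $F_j^c$ are bounded.

We prove $a_j>b_j$ on $[0,T]$ by induction on $j$. Lemma 9 and (4) give $a_0>b_0$. Lemma 3 and (4) give $a_j(0)>b_j(0)$. Suppose that the claim first fails at an index $j\ge1$, and let $t_0$ be the first crossing.

If $t_0-jk\ge2\sigma$, Lemma 9 gives the contradiction
$$a_j(t_0)\ge a_j(t_0-\sigma)-\omega(\sigma)>b_j(t_0-\sigma)-\omega(\sigma)\ge b_j(t_0).$$

If $jk-t_0\ge2\sigma$, choose $l\le j$ with $lk\in[\sigma,2\sigma]$. As in Case 2 of Proposition 6, we get the contradiction
$$a_j(t_0)\ge a_{j-l}(t_0)-\omega(lk)>b_{j-l}(t_0)-\omega(lk)\ge b_j(t_0).$$

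So $|t_0-jk|<2\sigma$, and both $b_j(t_0)$ and $b_{j-1}(t_0)$ are positive. Since $0<a_j(t_0)<\infty$, the sets $F_j$ and $F_{j-1}$ are nontrivial. Let $g$ be the potential of the step to $F_j$. Put
$$q=2\omega(\sigma)(t_0-jk)/\sigma^2,\qquad v=-b_j'(t_0)-\varepsilon=L\delta e^{-Lt_0}+2L\sigma+q.$$
By (S2) there are $x\in E(t_0)$ and $y$ with $\|x-y\|=b_j(t_0)\le\delta e^{-Lt_0}$ and $G(x,t_0,g(y))\le-v$.

On the other hand,
$$-d_{F_{j-1}}(y)\ge a_{j-1}(t_0)-\|x-y\|>b_{j-1}(t_0)-b_j(t_0)=-kq.$$
Thus $G(y,jk,g(y))>-q$, and therefore
$$G(x,t_0,g(y))>-q-L\delta e^{-Lt_0}-2L\sigma=-v.$$
This contradiction completes the induction.

For $j=\lfloor t/k\rfloor$ we obtain $a_j(t)>0$. Hence $E(t)\subset\operatorname{spt}F_j\subset\{u_k(\cdot,t)\ge\lambda'\}$. Let $k\to0$, and then $\lambda'\uparrow\lambda$. ∎

*Proof of Theorem B.* Let $w,w'$ be as in the statement. By Hahn's insertion theorem there is a continuous $u_0$ with $w(\cdot,0)\le u_0\le w'(\cdot,0)$. Using a cutoff, we can take it constant outside a compact set.

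Proposition 10 gives $w\le u$, and its dual gives $u\le w'$. This proves comparison, and hence uniqueness. Existence is Proposition 8. ∎

### 5.3 Consistency with regular evolutions

**Proposition 11.** *Let $E(t)=\{\varphi(\cdot,t)\ge0\}$, where $\varphi\in C^1(\mathbb R^N\times[0,T])$ is constant outside a compact set and $D_x\varphi\ne0$ on $\{\varphi=0\}$. Suppose that for each $t$ there is a continuous $f_t$ with*
$$\kappa_{E(t)}\le f_t,\qquad V\le-\psi(\nu)G(x,t,f_t(x))\quad\text{on }\partial E(t).$$
*Then $E(t)$ is a subflow.*

*Proof.* Property (S1) is clear. In the setting of (S2), the conclusion of Lemma 1 for $E(t_0)$ and $F$ fails for every $r>a(t_0)$. So its hypothesis fails too. By compactness there are $x\in E(t_0)$ and $y\in\operatorname{spt}F^c$ with $\|x-y\|=a(t_0)$ and $g(y)\le f_{t_0}(x)$.

The point $x$ is a nearest point of $E(t_0)$ to $y$. Hence $x\in\partial E(t_0)$, and $e=(y-x)/\|y-x\|$ satisfies $e\cdot\nu=\psi(\nu)$. Following the intersection of $\partial E(t)$ with the line $x+\mathbb Re$, we find
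$$a(t)\le a(t_0)+\frac V{\psi(\nu)}(t_0-t)+o(t_0-t).$$
Therefore $v\le V/\psi(\nu)\le-G(x,t_0,f_{t_0}(x))\le-G(x,t_0,g(y))$. ∎

## 6. Proof of Theorem C

For measurable $0\le v\le1$, put $\hat J(v)=\int_0^1J(\{v>s\})\,ds$. This functional is convex and lower semicontinuous in $L^1_{loc}$ [CGL]. By translation invariance it follows, as noted in [CMP1], that
$$\hat J(\varrho*v)\le\hat J(v)\tag{14}$$
for every nonnegative compactly supported mollifier $\varrho$.

**Step 1: a weak lower bound.** Suppose that $\chi_{C_n}\rightharpoonup v$ weakly* in $L^\infty$, and that all these functions equal the same constant outside a fixed ball. We claim that
$$\hat J(v)\le\liminf_nJ_n(C_n).\tag{15}$$
Indeed, $\varrho*\chi_{C_n}\to\varrho*v$ uniformly. So $\{\varrho*\chi_{C_n}>s\}\to\{\varrho*v>s\}$ for almost every $s\in(0,1)$. The Γ-liminf inequality, Fatou's lemma and (14) give
$$\hat J(\varrho*v)\le\liminf_n\hat J_n(\varrho*\chi_{C_n})\le\liminf_nJ_n(C_n).$$
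Letting $\varrho$ concentrate at $0$ proves (15).

**Step 2: a common modulus.** Given $\rho>0$, take a Euclidean ball $D$ centred at $0$ with $2D\subset B(0,\rho)$. Take a mollifier $\varrho$ supported in $D$ and a recovery sequence $D_n\to D$.

For large $n$ we have $|\varrho*\chi_{D_n}-\varrho*\chi_D|<1/4$. For $s\in(\frac14,\frac12)$, the set $A=\{\varrho*\chi_{D_n}>s\}$ then lies in $B(0,\rho)$ and contains the fixed nonempty open set $\{\varrho*\chi_D>3/4\}$. By (14), some such $s$ gives $J_n(A)\le4J(D)+1$.

The same applies to $J_n^*$. So there is a $\Lambda$ for which $(\rho,\Lambda)$ is admissible for $J$ and for every $J_n$. Hence all the moduli $\omega$ are bounded by a single function $\bar\omega$ with $\bar\omega(0+)=0$.

By (5) and (12), $u_h^n\to u^n$ as $h\to0$, uniformly in $n$. It therefore suffices to prove, for fixed $h$ and $m$, that $u_h^n(\cdot,mh)\to u_h(\cdot,mh)$ uniformly.

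**Step 3: induction on $m$.** The case $m=0$ is trivial. Assume the claim for $m-1$, and fix $\lambda>\lambda'$. Let $A_n^-,A_n$ be the sets at steps $m-1$ and $m$ of a $J_n$-flow from $\{u_0>\lambda\}$. Let $F^-,F$ be those of a $J$-flow from $\{u_0>\lambda'\}$. We show that
$$|A_n\setminus F|\to0.\tag{16}$$

By the induction hypothesis and (9), there is $\varepsilon>0$ with $\operatorname{gap}(A_n^-,F^-)\ge\varepsilon$ for large $n$. If $F^-$ is trivial, (16) is immediate. Otherwise let $g$ be the potential of the step to $F$, and define $f$ by
$$G(x,mh,f(x))=-(d_{F^-}(x)+\varepsilon)/h.$$
Then $f<g$ everywhere. By Lemmas 2 and 4, $\kappa_{A_n}\le f$ with respect to $J_n$.

Take a recovery sequence $F_n\to F$, and put $W_n=A_n\setminus F_n$. These sets lie in a fixed ball. This is clear if $F^c$ is bounded. Otherwise $F^-$ is bounded, and $A_n$ lies within distance $\bar\omega(h)$ of it. Submodularity gives
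$$J_n(F_n\cup W_n)\le J_n(F_n)+J_n(A_n)-J_n(A_n\setminus W_n)\le J_n(F_n)+\int_{W_n}f.$$

Let $w$ be a weak* limit point of $\chi_{W_n}$. It has bounded support and vanishes a.e. on $F$. Using first $\kappa_F\ge g$ and then (15), we get
$$J(F)+\int wg\le\int_0^1J(F\cup\{w>s\})\,ds=\hat J(\chi_F+w)\le J(F)+\int wf.$$
Since $f<g$, we have $w=0$. This proves (16).

The functions $u_h^n(\cdot,mh)$ are equicontinuous, and equal the same constant outside a fixed ball. Let $\bar u$ be a uniform limit point. By (9) and (16), the open set $\{\bar u>\lambda\}\cap\{u_h(\cdot,mh)<\lambda'\}$ is null, hence empty. As $\lambda>\lambda'$ were arbitrary, $\bar u\le u_h(\cdot,mh)$. Duality gives the reverse inequality. ∎

**Example.** Let $\pi\ge0$ be any measure with finite first moment that is not supported in a hyperplane. Put
$$J_\varepsilon(E)=\frac1\varepsilon\int|E\triangle(E+\varepsilon z)|\,d\pi(z),\qquad\phi(\nu)=\int|z\cdot\nu|\,d\pi(z).$$
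Then $J_\varepsilon\le P_\phi$. If $E_\varepsilon\to E$, then (14) and Fatou's lemma give $\liminf J_\varepsilon(E_\varepsilon)\ge\int\phi(D(\varrho*\chi_E))$ for every $\varrho$. So $J_\varepsilon$ Γ-converges to $P_\phi$.

By Theorem C the nonlocal flows converge to the $\phi$-curvature flow, with no regularity assumption on the kernel. If $\pi$ is supported on finitely many lines through the origin, the limit is a crystalline flow.

## References

[ACM] G. Anastasi, F. Cagnetti, M. Morini, *Anisotropic Minkowski flows: well-posedness and asymptotic behaviour*, arXiv:2611.05245.

[ATW] F. Almgren, J. E. Taylor, L. Wang, *Curvature-driven flows: a variational approach*, SIAM J. Control Optim. 31 (1993).

[B] Ph. Bénilan, *Équations d'évolution dans un espace de Banach quelconque et applications*, thesis, Orsay, 1972.

[CDNP] A. Cesaroni, L. De Luca, M. Novaga, M. Ponsiglione, *Stability results for nonlocal geometric evolutions and limit cases for fractional mean curvature flows*, arXiv:2003.02248.

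[CGL] A. Chambolle, A. Giacomini, L. Lussardi, *Continuous limits of discrete perimeters*, ESAIM Math. Model. Numer. Anal. 44 (2010).

[Ch] A. Chambolle, *An algorithm for mean curvature motion*, Interfaces Free Bound. 6 (2004).

[CL] M. G. Crandall, T. M. Liggett, *Generation of semi-groups of nonlinear transformations on general Banach spaces*, Amer. J. Math. 93 (1971).

[CMNP] A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione, *Existence and uniqueness for anisotropic and crystalline mean curvature flows*, J. Amer. Math. Soc. 32 (2019).

[CMP1] A. Chambolle, M. Morini, M. Ponsiglione, *Nonlocal curvature flows*, Arch. Ration. Mech. Anal. 218 (2015); arXiv:1409.1109.

[CMP2] A. Chambolle, M. Morini, M. Ponsiglione, *Existence and uniqueness for a crystalline mean curvature flow*, Comm. Pure Appl. Math. 70 (2017).

[CMR] F. Cagnetti, M. Morini, D. Reggiani, *A distributional approach to nonlocal curvature flows*; see also the account in [ACM].

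[DDP] L. De Luca, A. Diana, M. Ponsiglione, *Flat flows of periodic Lipschitz subgraphs for generalized nonlocal perimeters*, arXiv:2511.19309.

[DG] D. De Gennaro, *Variational nonlinear and nonlocal curvature flows*, arXiv:2506.05951.

[GP1] Y. Giga, N. Požár, *Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow*, Comm. Pure Appl. Math. 71 (2018).

[GP2] Y. Giga, N. Požár, *Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term*, SN Partial Differ. Equ. Appl. 1 (2020).

[I] T. Ilmanen, *The level-set flow on a manifold*, Proc. Sympos. Pure Math. 54, Part 1 (1993).

[K] Y. Kobayashi, *Difference approximation of Cauchy problems for quasi-dissipative operators and generation of nonlinear semigroups*, J. Math. Soc. Japan 27 (1975).

[LS] S. Luckhaus, T. Sturzenhecker, *Implicit time discretization for the mean curvature flow equation*, Calc. Var. Partial Differential Equations 3 (1995).
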